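\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\G{\mathcal{G}}
\newcommand\A{\mathcal{A}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\e{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\numberwithin{equation}{section}

\title[Phase mixing and optimal stabilization]{Phase Mixing and Optimal Stabilization of the Benjamin-Ono and Korteweg-de Vries equations in $L^2(\mathbb T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal decay rate of the periodic Benjamin-Ono and Korteweg-de Vries equations with a localized, mass-conserving damping. Every rate smaller than that of the linearized system holds for all data in $L^2(\T)$ of a given mean, with a constant independent of their size, and no larger rate does. We also find the exact decay law of large solutions and the asymptotic cost of reducing their norm, and we construct a time-independent feedback giving any prescribed rate uniformly in the data. These results rest on a phase mixing theorem: for most times, every large solution of either equation is weakly close to its mean, relative to its size.
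\end{abstract}

\maketitle

\section{Introduction}

We study real valued solutions of
\begin{equation}\label{eq}
u_t+\mathcal Pu-uu_x=f,\qquad x\in\T=\R/(2\pi\Z),
\end{equation}
in two cases. The choice $\mathcal P=\mathcal H\partial_x^2$, where $\mathcal H$ is the multiplier with symbol $-i\,\mathrm{sgn}(k)$, gives the Benjamin-Ono (BO) equation for internal waves in deep water. The choice $\mathcal P=\partial_x^3$ gives the Korteweg-de Vries (KdV) equation. A statement that names neither equation applies to both.

When $f=0$, the equation is globally well-posed in $L^2(\T)$ (see \cite{Bo,Mo}) and conserves
\[
[u]=\frac1{2\pi}\int_\T u\,dx\qquad\text{and}\qquad \|u\|^2=[u^2].
\]
We denote by $L^2_\mu$ the set of real functions in $L^2(\T)$ with mean $\mu$. To act on a small part of the circle without changing the mean, Russell and Zhang \cite{RZ} introduced forces of the form
\[
f=\G h,\qquad \G h=a\Big(h-\int_\T a\,h\,dx\Big),
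\]
where $a\ge0$ is smooth and $\int_\T a\,dx=1$. The support of $a$ may be arbitrarily small. The operator $\G$ is self-adjoint and vanishes on constants. The natural feedback $h=-\G u$ leads to the damped equation
\begin{equation}\label{damped}
u_t+\mathcal Pu-uu_x=-\G^2u,\qquad u(0)=u_0\in L^2_\mu.
\end{equation}
Its linearization at $\mu$ is generated on $L^2_0$ by $\A-\G^2$, where $\A=-\mathcal P+\mu\partial_x$ is skew-adjoint. The linear theory is due to Russell and Zhang for KdV and to Linares and Ortega for BO (see \cite{LRZ,LLR} for $\mu\neq0$).

\begin{TA}[\cite{RZ,LO}]
For every $T>0$ there is $C$ such that $\|w\|^2\le C\int_0^T\|\G e^{t\A}w\|^2dt$ for all $w\in L^2_0$. Moreover, the linear decay rate
\[
\lambda_*=-\lim_{t\to+\infty}\frac1t\log\|e^{t(\A-\G^2)}\|_{L^2_0\to L^2_0}
\]
is positive.
\end{TA}

The nonlinear problem \eqref{damped} was treated by Laurent, Rosier and Zhang for KdV. For BO it was treated by Laurent, Linares and Rosier, after Linares and Rosier \cite{LR} had used a stronger feedback of parabolic type.

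\begin{TB}[\cite{LRZ,LLR}]
For every $\mu\in\R$ and $R>0$ there are $C,\lambda>0$ such that the solutions of \eqref{damped} with $\|u_0\|\le R$ satisfy
\begin{equation}\label{decay}
\|u(t)-\mu\|\le Ce^{-\lambda t}\|u_0-\mu\|\qquad\forall t\ge0.
\end{equation}
\end{TB}

Theorem B is proved by compactness and unique continuation, and the dependence on $R$ is not known from that proof. One can make $\lambda$ independent of $R$ by enlarging $C$, but this still gives no estimate of the time that a large solution needs to reach the unit ball. The decay theorems for KdV on an interval \cite{PVZ,Pa} are semi-global in the same sense. So is the stabilization with arbitrary rate in \cite{LRZ}, which moreover uses a time-dependent feedback. Sharp rates have been obtained near equilibrium (see for instance \cite{NX}). Three questions about large data remain.

{\bf Optimal Decay Problem:} For which $\lambda$, if any, does \eqref{decay} hold with one constant $C$ on the whole of $L^2_\mu$?

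{\bf Rapid Stabilization Problem:} Can a time-independent feedback give such an estimate with $\lambda$ as large as we wish?

{\bf Control Cost Problem:} How large must a control be to reduce a large state by a given factor in a given time?

We answer these questions for both equations. The answers involve only $\lambda_*$ and the number
\[
\alpha=[a^2].
\]
Our main result says that the nonlinearity costs nothing in the decay rate, whatever the size of the data.

\begin{theorem}\label{main}
Let $\mu\in\R$.
\begin{itemize}
\item[(i)] (Optimal rate) For every $\lambda<\lambda_*$ there is $C=C(a,\mu,\lambda)$ such that the solution of \eqref{damped} satisfies \eqref{decay} for all $u_0\in L^2_\mu$. This is false for every $\lambda>\lambda_*$.
\item[(ii)] (Large data) We have $\lambda_*\le\alpha$, and for every $T>0$,
\[
\sup_{0\le t\le T}\Big|\frac{\|u(t)-\mu\|}{\|u_0-\mu\|}-e^{-\alpha t}\Big|\longrightarrow0\qquad\text{as }\|u_0\|\to\infty,\ u_0\in L^2_\mu.
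\]
For BO there is $C=C(a,\mu)$ such that, as long as $\|u(t)-\mu\|\ge C$,
\begin{equation}\label{law}
\Big|\log\frac{\|u(t)-\mu\|}{\|u_0-\mu\|}+\alpha t\Big|\le C\|u(t)-\mu\|^{-1/6}.
\end{equation}
\end{itemize}
\end{theorem}

Faster decay requires another feedback. It can be chosen time-independent, with bounded gain.

\begin{theorem}\label{rapid}
Let $\mu\in\R$ and $\lambda>0$. There is a smooth map $\mathcal K$ from $[0,\infty)$ to the bounded operators on $L^2_0$, constant near $0$ and near infinity, such that the solutions of
\[
u_t+\mathcal Pu-uu_x=\G h,\qquad h=-\mathcal K(\|u-\mu\|)(u-\mu),
\]
satisfy \eqref{decay} for all $u_0\in L^2_\mu$, with $C=C(a,\mu,\lambda)$.
\end{theorem}

To leading order, the cost of acting on a large state depends only on its norm.

\begin{theorem}\label{cost}
Let $\mu\in\R$, $T>0$ and $0<\vartheta<1$. For $u_0\in L^2_\mu$, let $\mathcal C(u_0)$ be the infimum of $(\int_0^T\|h\|^2dt)^{1/2}$ over the controls for which the solution of \eqref{eq} with $f=\G h$ and $u(0)=u_0$ satisfies $\|u(T)-\mu\|\le\vartheta\|u_0-\mu\|$. Then
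\[
\frac{\mathcal C(u_0)}{\|u_0\|}\longrightarrow\frac{1-\vartheta}{\sqrt{\alpha T}}\qquad\text{as }\|u_0\|\to\infty.
\]
\end{theorem}

Let us describe the difficulty. The flux in \eqref{eq} contains $u^2/2$, and it follows easily that the energy of a large solution is equidistributed on $\T$ on average in time. However, $\G$ does not see constants. A large solution that stayed nearly constant on the support of $a$ would hardly be damped. To obtain the exact rate we must show more generally that no large-scale profile can persist. This is the content of the next theorem, whose proof takes up most of the paper.

\begin{theorem}[Phase mixing]\label{mixing}
Let $u\in C([0,T],L^2(\T))$ solve \eqref{eq} with $f\in L^2(0,T;L^2_0)$. Let
\begin{equation}\label{RPhi}
R\ge\sup_{0\le t\le T}\|u(t)\|,\qquad \Phi=\Big(\frac1T\int_0^T\|f\|^2dt\Big)^{1/2}.
\end{equation}
\begin{itemize}
\item[(i)] For every $\eta>0$ there is $\delta>0$, depending only on $\eta$, such that
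\[
\frac1R+\frac1{RT}+\frac{\Phi}{R^2}\le\delta\quad\Longrightarrow\quad\frac1T\int_0^T\|u-[u]\|_{H^{-1}}^2\,dt\le\eta R^2.
\]
\item[(ii)] For BO there is an absolute constant $C$ such that, for $1\le K\le\min(RT,R^{2/3})$,
\[
\frac1T\int_0^T\|u-[u]\|_{H^{-4}}^2\,dt\le C\Big(\frac{R^2}{K}+\frac{K^{11}\Phi^2}{R^2}\Big).
\]
\end{itemize}
\end{theorem}

\begin{remark}
The scales in (i) are optimal. For $f=0$ and $R\geq1$, each Fourier coefficient of $u$ has time derivative $O(R^2)$, so no mixing occurs before times of order $1/R$. A force of size $O(R^2)$ keeps $R\cos x$ at rest.
\end{remark}

\begin{remark}
Theorem \ref{main}(i) has no analogue in $H^s$ for $s>0$. Take $u_0=R\cos x$ in \eqref{damped}. A bound $\|u(t)\|_{H^s}\le CR$, interpolated with Theorem \ref{mixing}, would give $\int_0^1\|u\|^2dt=o(R^2)$. This contradicts Theorem \ref{main}(ii).
\end{remark}

After rescaling, Theorem \ref{mixing} concerns the zero-dispersion limit. For a fixed initial profile, that limit was studied by Lax and Levermore \cite{LL} and Venakides \cite{Ve} for KdV, and by Miller and Xu \cite{MX}, Gassot \cite{Ga}, G\'erard \cite{Ge2} and M{\ae}hlen \cite{Ma} for BO. Here we need an estimate that is uniform on a ball of $L^2$, holds for long times and tolerates a force. Explicit solution formulas are then unavailable, and we work with local conservation laws.

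For BO we use the Lax pair as in G\'erard and Kappeler \cite{GK}, together with a variant of the commutator identity behind G\'erard's explicit formula \cite{Ge}. We show that the local density of states approximately solves a free transport equation. The conclusion is then a form of velocity averaging \cite{GLPS}.

For KdV the transport is not free. The guiding picture is El's kinetic equation for a soliton gas \cite{El}, in which the ratio of the density of states to the Lyapunov exponent is a Riemann invariant (see \cite{BDE}, and \cite{Doy} for recent work). We do not assume this picture. We derive the transport property directly from identities for Weyl functions, of the kind used in \cite{JM,Ko,KV}, by pairing conservation laws as in compensated compactness \cite{Ta}. The key point is a twist inequality: the effective velocity increases with the spectral parameter, with slope at least $4$. Neighboring spectral values therefore lose their relative phase. A Liouville argument in the spectral plane then shows that only constant states persist. This proof is by contradiction and gives no value of $\delta$. We also leave open the endpoint $\lambda=\lambda_*$ in Theorem \ref{main}.

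Section 2 contains notation and preliminary estimates. Theorem \ref{mixing} is proved in Section 3 for BO and in Section 4 for KdV. Theorem \ref{cost} is proved in Section 5, and Theorems \ref{main} and \ref{rapid} in Section 6. Two computations are deferred to the appendix.

\section{Notations and Preliminary Estimates}

We write $\langle u,v\rangle=[u\bar v]$, $e_k=e^{ikx}$ and $\widehat u(k)=\langle u,e_k\rangle$. For a solution with mean $\mu$ we set
\[
N(t)=\|u(t)-\mu\|.
\]
We use the following known facts on the Cauchy problem. For BO they are in \cite[Theorems 1.3 and 2.1, Sections 4.1 and 5.3]{LLR}. For KdV they follow from the contraction argument of \cite{Bo}, see also \cite{LRZ}. A Galilean transformation reduces them to $\mu=0$.

\begin{prop}\label{wp}
Let $\mu\in\R$ and $T>0$. For $u_0\in L^2_\mu$ and $f\in L^2(0,T;L^2_0)$, equation \eqref{eq} has a solution $u\in C([0,T],L^2_\mu)$ with $u(0)=u_0$. It is smooth if the data are smooth, and the map $(u_0,f)\mapsto u$ is Lipschitz on bounded sets. If $\iota=\|u_0-\mu\|+\|f\|_{L^2(0,T;L^2)}$ is small, then
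\[
\sup_{t\le T}\Big\|u(t)-\mu-e^{t\A}(u_0-\mu)-\int_0^te^{(t-t')\A}f(t')\,dt'\Big\|\le C\iota^2.
\]
\end{prop}

The word solution always refers to this one, so estimates need only be proved for smooth data. In particular,
\begin{equation}\label{energy}
\frac12\frac{d}{dt}N^2=\langle f,u-\mu\rangle.
\end{equation}
If $f$ is given by a feedback that is Lipschitz in $u$, Picard iteration and \eqref{energy} yield a unique global solution.

\begin{lemma}\label{lin}
Let $T,M>0$. Suppose that $f=-B(t)(u-\mu)$, where $B(t)$ and $B_0$ are operators on $L^2_0$ of norm at most $M$, and $\|B(t)-B_0\|\le\eta$. If $N(0)$ is small, depending on $T$ and $M$, then
\[
\sup_{t\le T}\|u(t)-\mu-e^{t(\A-B_0)}(u_0-\mu)\|\le C(T,M)\,\big(N(0)+\eta\big)N(0).
\]
\end{lemma}

\begin{proof}
By \eqref{energy}, $N(t)\le e^{Mt}N(0)$. By Proposition \ref{wp}, $u-\mu$ satisfies the Duhamel equation of $e^{t(\A-B_0)}(u_0-\mu)$ up to an error $O(N(0)^2+\eta N(0))$. Gronwall's lemma concludes the proof.
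\end{proof}

The next lemma reduces the computation of the dissipation to phase mixing.

\begin{lemma}\label{flux}
With the notation \eqref{RPhi} and $C=C(a)$, every solution of mean $\mu$ satisfies
\[
\Big|\frac1T\int_0^T\big(\|\G u\|^2-\alpha N^2\big)dt\Big|\le C\Big(\mu^2+R+\frac RT+\Phi+\frac1T\int_0^T\|u-\mu\|_{H^{-4}}^2dt\Big).
\]
\end{lemma}

\begin{proof}
Let $\phi$ be periodic with $\phi_x=a^2-\alpha$. Then
\[
\frac d{dt}[\phi u]=[u\,\mathcal P\phi]-\frac12[(a^2-\alpha)u^2]+[\phi f].
\]
Hence the time average of $[a^2u^2]-\alpha\|u\|^2$ is $O(R+R/T+\Phi)$. With $c=\int_\T au\,dx$ we have
\[
\|\G u\|^2=[a^2u^2]-2c[a^2u]+\alpha c^2,\qquad \|u\|^2=N^2+\mu^2.
\]
Both $c$ and $[a^2u]$ are $O(|\mu|+\|u-\mu\|_{H^{-4}})$.
\end{proof}

\section{Large data estimates for the Benjamin-Ono equation}

Let $u$ be a smooth solution of BO and let $R\ge1$ be as in \eqref{RPhi}. The functions $q(x,t)=\frac12u(-x,t)$ and $F(x,t)=\frac12f(-x,t)$ satisfy
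\[
q_t=\partial_x(|D|q-q^2)+F,\qquad D=-i\partial_x,\qquad\|q(t)\|\le R.
\]

\subsection{The Lax operator}
Let $\Pi$ be the orthogonal projection onto the Hardy space $L^2_+$ spanned by the $e_j$, $j\ge0$, and let $T_bh=\Pi(bh)$. On $L^2_+$ set
\[
L=D-T_q,\qquad B=i(T_{|D|q}-T_q^2).
\]
The Lax identity \cite{GK,Ge} gives
\begin{equation}\label{lax}
\partial_tL=[B,L]-T_F.
\end{equation}
The operator $L$ has an orthonormal basis of eigenfunctions $f_n$, $n\ge0$, and its eigenvalues satisfy $\lambda_{n+1}\ge\lambda_n+1$ \cite[Section 2]{GK}.

Fix $k\ge1$. Let $X=T_{e_{-k}}$, and let $P_k$ be the projection onto the span of $e_0,\dots,e_{k-1}$. In the appendix we check that
\begin{equation}\label{comm}
[X,L]=kX-XT_qP_k,\qquad [X,B+iL^2]=i(2kL+k^2)X-2iXT_qDP_k.
\end{equation}
Let $c_n=\langle Xf_n,f_n\rangle$. This is the $k$-th Fourier coefficient of $|f_n|^2$.

\begin{lemma}\label{cn}
We have
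\[
|c_n|\le1,\qquad\sum_n|c_n|\le R,\qquad\sum_n|\lambda_nc_n|\le(k+R)R,\qquad\sum_nc_n=\widehat q(k).
\]
\end{lemma}

\begin{proof}
The first bound holds because $\|X\|\le1$. Since $\langle[X,L]f_n,f_n\rangle=0$, \eqref{comm} gives
\[
c_n=\frac1k\sum_{j=0}^{k-1}\langle f_n,e_j\rangle\langle XT_qe_j,f_n\rangle.
\]
Now use the Cauchy-Schwarz inequality and Parseval's identity, with $\|XT_qe_j\|\le R$, $\|Le_j\|\le k+R$ and $\langle XT_qe_j,e_j\rangle=\widehat q(k)$.
\end{proof}

To handle a force that is only in $L^2$ we need a bound of Lieb-Thirring type. We follow Rumin's argument \cite{Ru}.

\begin{lemma}\label{LT}
For $\Lambda\ge R$,
\[
\Big\|\sum_n\frac{|f_n|^2}{\lambda_n^2+\Lambda^2}\Big\|\le\frac C\Lambda.
\]
\end{lemma}

\begin{proof}
By a dyadic decomposition it is enough to prove that $\varrho=\sum_{|\lambda_n|\le\Lambda}|f_n|^2$ satisfies $\|\varrho\|\le C\Lambda$ for all $\Lambda\ge R$. The spacing of the eigenvalues gives $[\varrho]\le3\Lambda$. Bessel's inequality gives $\sum_n|P_jf_n(x)|^2\le j$. Hence
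\[
\sum_{|\lambda_n|\le\Lambda}\langle Df_n,f_n\rangle=\sum_{j\ge1}\sum_{|\lambda_n|\le\Lambda}\|f_n-P_jf_n\|^2
\ge\Big[\sum_{j\ge1}(\sqrt\varrho-\sqrt j)_+^2\Big]\ge\frac16\|\varrho\|^2-[\varrho].
\]
The left side equals $\sum_{|\lambda_n|\le\Lambda}\lambda_n+[q\varrho]$, which is at most $3\Lambda^2+R\|\varrho\|$.
\end{proof}

\subsection{Transport of the density of states}

\begin{lemma}\label{transport}
Let $\Lambda\ge R$, $\phi\in C_c^\infty(-2,2)$ and $\varphi(\lambda)=\phi(\lambda/\Lambda)$. Then
\[
\Big|\frac d{dt}\sum_n\varphi(\lambda_n)c_n-2ik\sum_n\lambda_n\varphi(\lambda_n)c_n\Big|\le2k^2R\|\phi\|_{L^\infty}+C\|\phi\|_{C^3}\|F\|.
\]
\end{lemma}

\begin{proof}
The first sum is $\tr(\varphi(L)X)$. We use the Helffer-Sj\"ostrand formula \cite[Chapter 2]{Da},
\[
\varphi(L)=\frac\Lambda\pi\int_\C\bar\partial\tilde\phi(w)\,\mathcal R_w\,d^2w,\qquad\mathcal R_w=(L-\Lambda w)^{-1},
\]
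where $\tilde\phi$ is supported in $|w|\le3$ and $|\bar\partial\tilde\phi|\le C\|\phi\|_{C^3}|\im w|^2$. Since $\mathcal R_w$ is Hilbert-Schmidt and $\partial_tL$ is bounded, $\varphi(L)$ is differentiable in trace norm. By \eqref{lax},
\[
\partial_t\mathcal R_w=[B,\mathcal R_w]+\mathcal R_wT_F\mathcal R_w.
\]
Factor $F$ through $|F|^{1/2}$. By Lemma \ref{LT}, the trace norm of the last term is at most
\[
\Big[|F|\sum_n\frac{|f_n|^2}{|\lambda_n-\Lambda w|^2}\Big]\le\frac{C\|F\|}{\Lambda|\im w|^2}.
\]
Therefore
\[
\frac d{dt}\tr(\varphi(L)X)=\sum_n\varphi(\lambda_n)\langle[X,B]f_n,f_n\rangle+O(\|\phi\|_{C^3}\|F\|).
\]
Since $\langle[X,L^2]f_n,f_n\rangle=0$, \eqref{comm} gives
\[
\langle[X,B]f_n,f_n\rangle=i(2k\lambda_n+k^2)c_n-2i\langle XT_qDP_kf_n,f_n\rangle.
\]
Finally, $\sum|c_n|\le R$, and $2XT_qDP_k$ has trace norm at most $2\sum_{j<k}jR\le k^2R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing} for BO]
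Split $[0,T]$ into intervals of equal length $\tau\in[K/(2R),K/R]$, and note that $\tau\le1$. Let $I=[t_0,t_0+\tau]$ be one of them. Take $\Lambda=R\sqrt K$ and $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. By Lemma \ref{cn}, at each time,
\[
\Big|\widehat q(k)-\sum_n\chi(\lambda_n/\Lambda)c_n\Big|\le\frac{2kR}{\sqrt K}.
\]
Fix $t\in I$. At time $t'\in[t_0,t]$ apply Lemma \ref{transport} to $\varphi(\lambda)=\chi(\lambda/\Lambda)e^{2ik\lambda(t-t')}$. The derivative of $\varphi$ in $t'$ cancels the transport term. Moreover $\|\phi\|_{C^3}\le Ck^3K^{9/2}$ and $R\tau\le K\le R/\sqrt K$. Integrating in $t'$, we get
\[
\widehat q(k,t)=\sum_n\chi\Big(\frac{\lambda_n(t_0)}\Lambda\Big)c_n(t_0)e^{2ik\lambda_n(t_0)(t-t_0)}+O\Big(\frac{k^2R}{\sqrt K}+k^3K^{9/2}\int_I\|F\|\,dt'\Big).
\]
The frequencies in this sum are at least $2$ apart. By the direct inequality of Ingham \cite{In}, the square of its $L^2(I)$ norm is at most $C\sum|c_n|^2\le CR\le C\tau R^2/K$. Thus
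\[
\int_I|\widehat q(k,t)|^2dt\le Ck^6\Big(\frac{\tau R^2}K+\frac{K^{11}}{R^2}\int_I\|F\|^2dt\Big).
\]
Summing over $I$, and then over $k$ with weight $k^{-8}$, proves (ii). Part (i) follows by choosing $K$ large, then $\delta$ small, and interpolating with $\|u\|\le R$.
\end{proof}

\section{Large data estimates for the Korteweg-de Vries equation}

\subsection{A contradicting sequence}
Suppose that Theorem \ref{mixing}(i) fails for KdV for some $\eta$, along a sequence $\delta=\delta_j\to0$. Approximate the solutions by smooth ones, and put $\e=R^{-1/2}$ and $v(x,t)=u(x,t/R)/(6R)$. Then
\begin{equation}\label{kdv}
v_t+\e^2v_{xxx}-6vv_x=F,\qquad\|v(t)\|\le1,
\end{equation}
on an interval of length at least $1/\delta$, on which the average of $\|F\|$ is at most $\delta$. Cut it into equal pieces of length $S\in[\delta^{-1/2},2\delta^{-1/2}]$. The proportion of pieces on which $\int\|F\|dt>\delta^{1/4}$ tends to zero. Choosing a suitable piece, we get a sequence of smooth solutions of \eqref{kdv} on $[0,S]$ with
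\begin{equation}\label{seq}
\e\to0,\quad S\to\infty,\quad\int_0^S\|F\|\,dt\to0,\quad\frac1S\int_0^S\|v-[v]\|_{H^{-1}}^2dt\ge c>0.
\end{equation}
We shall show that this is impossible.

In this section the index $j$ is omitted and $o(1)$ refers to $j\to\infty$. \emph{A prime on a function denotes $\e\partial_x$.} The spectral parameter is $z=s+iy\in\C_+$, so $y>0$. Constants $C_z$, and those in $O_z(\cdot)$, are independent of $j$ and $t$ and locally bounded in $z\in\C_+$.

\subsection{Weyl functions}
Let $\psi_\pm$ be nonzero solutions of $-\psi''+v\psi=z\psi$ on $\R$ that are square integrable at $\pm\infty$. The Weyl functions $m_\pm=\psi_\pm'/\psi_\pm$ are periodic in $x$, smooth in $(x,t)$ and holomorphic in $z$. They satisfy
\begin{equation}\label{ric}
m_\pm'+m_\pm^2=v-z,\qquad b_\pm:=\pm\im m_\pm=\frac{y}{\e|\psi_\pm(x)|^2}\Big|\int_x^{\pm\infty}|\psi_\pm|^2\Big|>0.
\end{equation}
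We write $m=m_+$, $b=b_+$, $\dot m=\partial_zm$, and
\[
g=\frac yb,\qquad G=\frac1{m_--m_+},\qquad n=2\im G=2|G|^2(b_++b_-).
\]
Thus $G$ is the diagonal Green's function. From \eqref{ric},
\begin{equation}\label{ode}
g'=2g\re m+g^2,\quad G'=1+2mG,\quad\dot m'=-1-2m\dot m,\quad(\dot mG)'=\dot m-G.
\end{equation}
The definitions, and the Schwarz-Pick lemma for $m:\C_+\to\C_+$, give
\begin{equation}\label{point}
|G|\le1/b_\pm,\qquad y|G|^2\le gn,\qquad|g\dot m|\le1.
\end{equation}
Let $\kappa=\sqrt{-z}=\kappa_1-i\kappa_2$, with $\kappa_1,\kappa_2>0$ and $2\kappa_1\kappa_2=y$.

\begin{lemma}\label{static}
We have
\begin{equation}\label{L4}
[(y/b_\pm)^4]\le C(1+|z|)^2,\qquad\frac1{[g]}+\big[\,|m|+|\log g|+|\log(m-\kappa)|\,\big]\le C_z,
\end{equation}
and
\begin{equation}\label{expan}
-m=\kappa+\frac v{2\kappa}+\big(\log(m-\kappa)\big)'+\rho,\qquad[\,|\rho|\,]\le\frac1{4|\kappa|y}.
\end{equation}
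\end{lemma}

\begin{proof}
Fix $x$ and let $Q^2=\mathcal Mv(x)+|z|$, where $\mathcal M$ is the uncentered Hardy-Littlewood maximal operator. On $I=[x,x+\theta\e/Q]$, the function $\psi_+$ differs from its first order Taylor polynomial at $x$ by at most
\[
\e^{-2}|I|\int_I|v-z|\;\sup_I|\psi_+|\le\theta^2\sup_I|\psi_+|.
\]
For a small absolute $\theta$ it follows that $\int_I|\psi_+|^2\ge c|I||\psi_+(x)|^2$. Hence $y/b_+\le CQ$ by \eqref{ric}, and likewise $y/b_-\le CQ$. The maximal inequality in $L^2$ gives the first bound in \eqref{L4}.

Next let $w=|m+\kappa|^2/b$. Since $m'=v-(m-\kappa)(m+\kappa)$, we find
\[
w'=2\kappa_1w+\frac{2v\re(m+\kappa)}b+\frac{y|m+\kappa|^2}{b^2}\ge2\kappa_1w-\frac{v^2}y.
\]
Therefore $[w]\le1/(2\kappa_1y)$. From $b\le\kappa_2+|m+\kappa|$ we get $|m+\kappa|\le w+\kappa_2$, so $[\,|m|\,]\le C_z$. The rest of \eqref{L4} follows from $[g]\ge y/[b]$, $|\log g|\le g+b/y$ and $\im(m-\kappa)\ge\kappa_2$.

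Dividing the formula for $m'$ by $m-\kappa$ gives \eqref{expan} with
\[
\rho=-\frac{v(m+\kappa)}{2\kappa(m-\kappa)}.
\]
As $|m-\kappa|^2\ge4b\kappa_2$, we have $|\rho|\le|v|\sqrt w/(4|\kappa|\sqrt{\kappa_2})$. The Cauchy-Schwarz inequality ends the proof.
\end{proof}

The densities $g$ and $n$ obey balance laws. Set
\[
V=8s-2v+4|m|^2,\qquad J=2\im\big(G\,(8z-2v+4m_+m_-)\big).
\]

\begin{lemma}\label{balance}
We have
\begin{equation}\label{bal}
g_t=\partial_x(gV)+E_1,\qquad n_t=\partial_xJ+E_2,
\end{equation}
with $[\,|E_1|+|\nabla_{s,y}E_1|+|E_2|\,]\le C_z\|F\|$. Moreover, with $\partial_z=\frac12(\partial_s-i\partial_y)$,
\begin{align}
g\,(J-Vn)&=16\,y\,g\re G+8y\re G',\label{cross}\\
g^2\,\partial_zV&=g^2(6-4g\dot m)+2(g^2\dot m)'.\label{twist}
\end{align}
\end{lemma}

\begin{proof}
Define $r_\pm=\partial_tm_\pm-\partial_x\big((2v+4z)m_\pm-v'\big)$. In the appendix we check that $r_\pm'+2m_\pm r_\pm=F$, and that \eqref{bal} holds with
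\[
E_1=-y\,b^{-2}\im r_+,\qquad E_2=2\im\big(G^2(r_+-r_-)\big).
\]
By \eqref{ric}, $\pm(|r_\pm|/b_\pm)'\ge y|r_\pm|/b_\pm^2-|F|/b_\pm$ almost everywhere. Taking means and using \eqref{L4}, we get $[\,|r_\pm|/b_\pm^2]\le C_z\|F\|$. With \eqref{point}, this bounds $E_1$ and $E_2$. The bound on $\nabla_{s,y}E_1$ follows from Cauchy's estimate for the holomorphic function $r_+$ and Harnack's inequality for the positive harmonic function $b$.

Since $m_--\bar m=1/G+2ib$ and $2mG=G'-1$,
\[
gG\,(8z-2v+4mm_--V)=8iy\,gG+4gm+4iy(G'-1).
\]
Twice the imaginary part of this is \eqref{cross}. Finally $\partial_zV=4+4\bar m\dot m$, while \eqref{ode} gives $(g^2\dot m)'=2g^2\bar m\dot m+2g^3\dot m-g^2$. This proves \eqref{twist}.
\end{proof}

\subsection{Transport and twist}
We use $g$ to define a moving angle on $\T$. Put
\[
p=\frac g{[g]},\qquad Y(x,t,z)=\int_0^xp\,dx_1,\qquad\sigma(t,z)=\int_0^t(pV)(0,t_1,z)\,dt_1.
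\]
Note that $Y(x+2\pi)=Y(x)+2\pi$ and $[p^2]\ge1$. The next lemma says that, near the real axis, $n\,dx$ is almost stationary in the angle $Y+\sigma$, and that the speed of rotation increases with $s$.

\begin{lemma}\label{angle}
Let $k\ge1$ and $|z|\le A$. Then
\begin{equation}\label{cons}
\Big|\frac d{dt}\big(e^{ik\sigma}[e^{ikY}n]\big)\Big|\le C(A)\,k\,\frac{(y[n])^{1/2}}{[g]}+C_zk^2(\e+\|F\|).
\end{equation}
For $\partial=\partial_s$ or $\partial_y$,
\begin{equation}\label{dsigma}
\frac d{dt}\big(\partial\sigma+[p\,\partial Y]\big)=[p^2\,\partial V]+O_z(\|F\|).
\end{equation}
Finally,
\begin{equation}\label{twist2}
4[p^2]\le[p^2V_s]\le20[p^2],\qquad\big|[p^2V_y]\big|\le8[p^2].
\end{equation}
\end{lemma}

\begin{proof}
We have $p_t=\partial_x(pV)+E_3$, where $E_3=(E_1-p[E_1])/[g]$ has mean zero and obeys the same bounds as $E_1$. Thus $X=Y+\sigma$ satisfies $X_x=p$ and $X_t=pV+\int_0^xE_3$. The function $e^{ikX}$ is periodic, so an integration by parts gives
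\[
\frac d{dt}[e^{ikX}n]=-ik\,[e^{ikX}p\,(J-Vn)]+O_z(k\|F\|).
\]
Insert \eqref{cross}. By \eqref{point} and \eqref{L4},
\[
y[g|G|]\le[g^3]^{1/2}(y[n])^{1/2}\le C(A)(y[n])^{1/2},\qquad\big|[e^{ikX}\re G']\big|\le k\e[p|G|]\le C_zk\e.
\]
This proves \eqref{cons}. The function $\partial X$ is also periodic, and therefore
\[
\frac d{dt}[p\,\partial X]=\big[p\,\partial(pV)-pV\partial p\big]+[E_3\,\partial Y]+\Big[p\int_0^x\partial E_3\Big].
\]
This is \eqref{dsigma}. By \eqref{twist}, $[p^2\partial_zV]=[p^2(6-4g\dot m)]$, and \eqref{twist2} follows from $|g\dot m|\le1$.
\end{proof}

\subsection{Limit states}
The \emph{state} of $v$ at time $t$ is the triple of functions
\[
(\Gamma,\Theta,W)(x,z)=\frac1{2\pi}\int_0^x(g,n,v)\,dx_1,\qquad(x,z)\in[0,2\pi]\times\C_+.
\]
Since $b$ and $n$ are positive and harmonic in $z$, each derivative in $(s,y)$ of $g$ or $n$ is bounded by $C_zg$. By \eqref{L4} and the Arzel\`a-Ascoli theorem, all states lie in a compact metrizable space. The topology is that of locally uniform convergence of the functions and of their derivatives in $(s,y)$. A \emph{limit state} is a limit of states taken along a subsequence $j\to\infty$, at arbitrary times.

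Pass to a subsequence along which the initial states converge. By \eqref{bal} and \eqref{seq}, there is a function $\gamma$ such that
\[
[g](t,z)\to\gamma(z)\quad\text{uniformly in $t\in[0,S]$ and locally uniformly in $z$.}
\]
We may also assume that the law of the state at a uniformly random time in $[0,S]$ converges weakly to a probability measure $\PP$. It is carried by the limit states. We write $\E$ for its expectation.

\begin{lemma}\label{limit}
For every limit state, $\Gamma(x,\cdot)$ is harmonic in $\C_+$ and $\Theta=\Gamma_y$. The functions $\Gamma$ and $\Gamma_y$ are nondecreasing in $x$, with $\Gamma(2\pi,\cdot)=\gamma$ and
\begin{equation}\label{dom}
0\le\Gamma\le\gamma\le C(1+|z|)^{1/2},\qquad0\le\Gamma_y\le\gamma_y.
\end{equation}
Moreover,
\begin{equation}\label{asym}
\Big|\Gamma(x,z)-\re\Big(\frac{x\kappa}\pi+\frac{W(x)}\kappa\Big)\Big|\le\frac1{2|\kappa|y}.
\end{equation}
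\end{lemma}

\begin{proof}
By \eqref{ode}, $g+2\re m=(\log g)'$ and $n-2\im\dot m=-2\im(\dot mG)'$. These two expressions and $(\log(m-\kappa))'$ are of the form $\e\partial_x$ of a function bounded in $L^1(\T)$, by \eqref{point} and \eqref{L4}. Tested against a smooth function $\phi(x)$, they tend to zero locally uniformly in $z$. The function $-2[\phi\re m]$ is harmonic, with $y$-derivative $2[\phi\im\dot m]$. Hence $\int\phi\,d_x\Gamma$ is harmonic, with $y$-derivative $\int\phi\,d_x\Theta$. Now let $\phi$ increase to the indicator function of $(0,x)$, which is allowed since $g,n,v$ are bounded in $L^2$. The same argument applied to \eqref{expan} gives \eqref{asym}. The other claims follow from $g,n>0$ and \eqref{L4}.
\end{proof}

In particular $[n]\to\gamma_y$ uniformly in $t$. The harmonic function $\gamma_y\ge0$ is not identically zero, by \eqref{asym}, so it is positive.

By monotonicity in $y$, the vertical limits $\Gamma(x,s)$ and $\gamma(s)$ exist at every $s\in\R$, and
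\begin{equation}\label{vert}
\int_0^y|\Gamma_y(x,s+iy_1)|\,dy_1\le d(s,y):=\gamma(s+iy)-\gamma(s).
\end{equation}
We also have, for $|s|\le A$, $y\le1$ and $|s_1-s|\le Ay$,
\begin{equation}\label{hor}
y\,|\Gamma_s(x,s_1+iy)|\le C(A)\big(\sqrt y+d(s,\sqrt y)\big).
\end{equation}
Indeed, a nonnegative harmonic function $H$ on $\C_+$ satisfies $|\nabla H|\le H/y$. Applying this to $\Gamma$ and $\Gamma_y$ gives
\[
|\Gamma_s(x,s_1+iy)|\le\frac{\gamma(s_1+i\sqrt y)}{\sqrt y}+\frac1y\int_y^{\sqrt y}\gamma_y(s_1+iy_1)\,dy_1,
\]
and Harnack's inequality allows us to replace $s_1$ by $s$ in the integral. By \eqref{vert} and \eqref{hor}, $\Gamma(x,\cdot)$ converges nontangentially at every real point.

Write $\gamma_y=P[\nu]+c_0y$, where $P$ is the Poisson integral and $\nu\ge0$ satisfies $\int(1+s^2)^{-1}d\nu<\infty$. Up to constant factors, $\gamma$ and $\nu$ are the limiting Lyapunov exponent and density of states. The measure $\nu$ has no atoms, because $\int_0^1\gamma_y(s+iy)\,dy<\infty$ for all $s$.

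We use the relative Fatou theorem \cite{Do}: if $H_1\ge0$ and $H_2>0$ are harmonic with boundary measures $\nu_1,\nu_2$, then $H_1/H_2$ has the finite vertical limit $d\nu_1/d\nu_2$ at $\nu_2$-almost every point. Take $H_2=\gamma_y$. The choice $H_1=1$ gives
\begin{equation}\label{low}
y/\gamma_y(s+iy)\to0\quad\text{as $y\to0$, for $\nu$-a.e.\ $s$.}
\end{equation}
Next take $H_1=\Gamma_y(x,\cdot)$, with $x$ in a countable dense set. For each limit state and $\nu$-a.e.\ $s$, the probability measures $d_x\Gamma_y(x,s+iy)/\gamma_y(s+iy)$ then converge weakly to a probability measure $\pi_s$ on $[0,2\pi]$.

\subsection{Loss of phase}
For $k\ge1$ and $z\in\C_+$, the quantity $Z_k(z)=[e^{ikY}n]/[n]$ is a function of the state, namely
\[
Z_k(z)=\frac1{\Theta(2\pi,z)}\int_0^{2\pi}\exp\Big(2\pi ik\frac{\Gamma(x,z)}{\Gamma(2\pi,z)}\Big)\,d_x\Theta(x,z).
\]
This function is bounded by $1$ and continuous at every limit state. For a limit state, if $\gamma(s)>0$ and $\pi_s$ exists, \eqref{vert} shows that $Z_k(s+iy)$ converges as $y\to0$ to
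\[
Z_k(s)=\int\exp\Big(2\pi ik\frac{\Gamma(x,s)}{\gamma(s)}\Big)\,d\pi_s(x).
\]

\begin{prop}\label{dephase}
For every $k\ge1$ and $\nu$-a.e.\ $s$ with $\gamma(s)>0$, we have $Z_k(s)=0$ $\PP$-almost surely.
\end{prop}

\begin{proof}
By the theorems of Fubini, Egorov and Lusin, the set $\{\gamma>0\}\subset\R$ is, up to a $\nu$-null set, a countable union of compact sets $\Sigma$ with the following properties.
\begin{itemize}
\item On $\Sigma$, $\gamma\ge\gamma_0>0$, \eqref{low} holds, and $d(s,y)\to0$ uniformly as $y\to0$.
\item For each $s\in\Sigma$ the limit $Z_k(s)$ exists almost surely, and $s\mapsto Z_k(s)$ is continuous from $\Sigma$ to $L^1(\PP)$.
\end{itemize}
Fix such a set. Since $\nu$ has no atoms, it suffices to treat its non-isolated points.

\emph{Step 1: the relative phase.} By \eqref{L4} there is $M\ge1$ such that $[p^2]\le M$ whenever $\mathrm{dist}(z,\Sigma)\le2$ and $[g]\ge\gamma_0/3$. Set $\theta=1/(8M)$. Let $s,s+h\in\Sigma$ with $h>0$ small, let $0<y<\theta h$, and put
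\[
z_1=s+iy,\qquad z_2=s+h+iy.
\]
Join $z_1$ to $z_2$ by the path $\mathcal L$ that goes up to height $\theta h$, across, and down. By \eqref{vert} and \eqref{hor}, for small $h$ we have $\gamma\ge\gamma_0/2$ on $\mathcal L$. The same estimates show that, for every limit state, $Y=2\pi\Gamma/\gamma$ satisfies
\begin{equation}\label{var}
\int_{\mathcal L}\sup_x|\partial_{\mathcal L}Y|\,|dz|\le\omega(h).
\end{equation}
Here $\partial_{\mathcal L}$ is the tangential derivative, and $\omega(h)\to0$ as $h\to0$, independently of $s$, $y$ and the state.

Keep $s,h,y$ fixed and let $j\to\infty$. By compactness, the states of our sequence satisfy \eqref{var} with $\omega(h)+o(1)$, uniformly in $t$. Also $1\le[p^2]\le M$ on $\mathcal L$ for large $j$. Integrating \eqref{dsigma} along $\mathcal L$ and in time, we obtain
\begin{equation}\label{phase}
\sup_{t\le S}|\sigma(t,z_2)-\sigma(t,z_1)-\beta(t)|\le2\omega(h)+o(1),
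\end{equation}
where $\beta(0)=0$ and $d\beta/dt=\int_{\mathcal L}[p^2\partial_{\mathcal L}V]\,|dz|$. By \eqref{twist2}, the horizontal segment contributes between $4h$ and $20Mh$ to this integral. The vertical segments together contribute at most $16M\theta h=2h$ in absolute value. Thus
\begin{equation}\label{speed}
2h\le\frac{d\beta}{dt}\le22Mh.
\end{equation}

\emph{Step 2: averaging in time.} Let $I\subset[0,S]$ be an interval of length $\pi/(kh)$, and set
\[
\tau=\frac1h\sum_{l=1,2}\Big(\frac y{\gamma_y(z_l)}\Big)^{1/2}.
\]
Below, implicit constants depend only on $\Sigma$, $\gamma_0$ and $k$. By \eqref{cons}, there are numbers $A_1,A_2$ of modulus at most $1$ such that
\[
e^{ik\sigma(t,z_l)}Z_k(z_l)=A_l+O(\tau)+o(1)\qquad\text{on }I,
\]
uniformly in $I$. With \eqref{phase} this gives
\[
|Z_k(z_1)-Z_k(z_2)|=|A_1-A_2e^{-ik\beta(t)}|+O(\tau+\omega(h))+o(1).
\]
By \eqref{speed}, $k\beta$ increases by at least $2\pi$ on $I$, and
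\[
\frac1{|I|}\int_I|A_1-A_2e^{-ik\beta}|\,dt\ge\frac1{22\pi M}\int_0^{2\pi}|A_1-A_2e^{i\phi}|\,d\phi\ge\frac{\max(|A_1|,|A_2|)}{11M}.
\]
Since $S\to\infty$, such intervals fill $[0,S]$ up to a vanishing proportion. Summing over them and letting $j\to\infty$, we get
\[
\E|Z_k(z_1)|+\E|Z_k(z_2)|\le C\big(\E|Z_k(z_1)-Z_k(z_2)|+\tau+\omega(h)\big).
\]

\emph{Step 3: passage to the real axis.} Let $y\to0$. Then $\tau\to0$ by \eqref{low}, so
\[
\E|Z_k(s)|+\E|Z_k(s+h)|\le C\big(\E|Z_k(s)-Z_k(s+h)|+\omega(h)\big).
\]
The right side tends to zero with $h$, by uniform continuity on $\Sigma$. Hence $\E|Z_k|$ vanishes at every non-isolated point of $\Sigma$.
\end{proof}

\subsection{End of the proof of Theorem \ref{mixing}}
By Proposition \ref{dephase} and Fubini's theorem, $\PP$-almost every limit state satisfies $Z_k(s)=0$ for all $k\ge1$, for $\nu$-a.e.\ $s$ with $\gamma(s)>0$. Fix such a state.

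For these $s$, the continuous nondecreasing map $x\mapsto\Gamma(x,s)/\gamma(s)$ sends $\pi_s$ to the Lebesgue measure on $[0,1]$. Hence $\pi_s$ has no atoms and $\pi_s([0,x])=\Gamma(x,s)/\gamma(s)$. In other words,
\begin{equation}\label{equil}
\lim_{y\to0}\frac{\Gamma_y(x,s+iy)}{\gamma_y(s+iy)}=\frac{\Gamma(x,s)}{\gamma(s)}\qquad\text{for all }x.
\end{equation}
Fix $x$ and let $U=\Gamma(x,\cdot)-\frac x{2\pi}\gamma$. By \eqref{dom}, $|U|\le\gamma$ and $U_y=P[H\nu]+c_1y$ with $|H|\le1$. By \eqref{equil} and the relative Fatou theorem, $H=U/\gamma$ $\nu$-a.e.\ on $\{\gamma>0\}$. On $\{\gamma=0\}$ we have $U=0$. Therefore
\begin{equation}\label{sign}
U(s)H(s)\ge0\qquad\text{for $\nu$-a.e.\ }s.
\end{equation}

We claim that the even extension of $U^2$ across $\R$ is subharmonic in $\C$, in the sense of distributions. Let $\phi\ge0$ be a test function, even in $y$. By Green's formula,
\[
\iint_{y>\eta}U^2\Delta\phi\,ds\,dy\ge\int_{y=\eta}\big(2\phi\,UU_y-U^2\phi_y\big)\,ds.
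\]
The terms containing $\phi_y$ and $c_1y$ are $O(\eta)$. If $P_\eta$ is the Poisson kernel, the remaining term equals
\[
2\int P_\eta*\big((\phi U)(\cdot+i\eta)\big)\,H\,d\nu.
\]
The convolution is bounded by $C/(1+s^2)$. It converges to $(\phi U)(s)$ at every $s$, since $U$ is locally bounded and converges nontangentially. The term thus tends to $2\int\phi\,UH\,d\nu$, which is nonnegative by \eqref{sign}. This proves the claim.

Put $W_0(x)=W(x)-\frac x{2\pi}W(2\pi)$. By \eqref{asym},
\begin{equation}\label{Uasym}
U(z)=W_0(x)\re\frac1\kappa+O\Big(\frac1{|\kappa|y}\Big).
\end{equation}
Together with \eqref{dom}, this gives $U^2\le C\min\big(1+|z|,\ |z|^{-1}(1+y^{-2})\big)$. The integral of $U^2$ over $\{|z|\le r\}$ is therefore $O(r)$ as $r\to\infty$. The mean value inequality on large discs now forces $U=0$. Letting $z=iy\to i\infty$ in \eqref{Uasym}, we obtain $W_0(x)=0$.

Thus $\E\sup_x|W_0|^2=0$. Now $\sup_x|W_0|$ is a continuous function of the state, and $\|v-[v]\|_{H^{-1}}\le C\sup_x|W_0|$ along the sequence. This contradicts the last condition in \eqref{seq}, and Theorem \ref{mixing} is proved.\qed

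\section{Control Results}

From now on the two equations are treated together. Phase mixing enters only through the following statement.

\begin{prop}\label{equi}
Fix $\mu$, $T$ and $M$. Uniformly over the solutions of \eqref{eq} in $L^2_\mu$ with $\|f\|_{L^2(0,T;L^2)}\le MN(0)$,
\[
\sup_{t\le T}\Big|\int_0^t\big(\|\G u\|^2-\alpha N^2\big)\,dt'\Big|=o(N(0)^2)\qquad\text{as }N(0)\to\infty.
\]
For BO the left side is $O(N(0)^{11/6})$.
\end{prop}

\begin{proof}
By \eqref{energy} we may take $R=CN(0)$ in \eqref{RPhi}. For $t\le R^{-5/6}$ the integral is $O(R^{7/6})$. For larger $t$, the quantities attached to $[0,t]$ satisfy $Rt\ge R^{1/6}$ and $t\Phi^2\le CR^2$, so $\Phi=O(R^{17/12})$. Apply Lemma \ref{flux} and Theorem \ref{mixing} on $[0,t]$, with $K=R^{1/6}$ in the case of BO.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cost}]
Consider controlled solutions $u_j$ with $R_j=N_j(0)\to\infty$ and $\|h_j\|_{L^2(0,T;L^2)}=O(R_j)$. By \eqref{energy}, $N_j/R_j$ is bounded in $H^1(0,T)$. Along a subsequence it converges uniformly to some $\rho$. By Proposition \ref{equi},
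\begin{equation}\label{weak}
R_j^{-2}\|\G u_j\|^2\rightharpoonup\alpha\rho^2\qquad\text{weakly-* in }L^\infty(0,T).
\end{equation}
Suppose that $N_j(T)\le\vartheta R_j$, and let $T_1\le T$ be the first time at which $\rho=\vartheta$. By \eqref{energy},
\[
R_j-N_j(T_1)\le\|h_j\|_{L^2(0,T;L^2)}\Big(\int_0^{T_1}\frac{\|\G u_j\|^2}{N_j^2}\,dt\Big)^{1/2}.
\]
The integral tends to $\alpha T_1\le\alpha T$. This proves the lower bound.

For the upper bound, choose $c$ with $1-\vartheta<cT<1$ and use the feedback
\[
h_j=-\frac c{\alpha(1-ct)}\,\G u_j.
\]
By \eqref{energy} and \eqref{weak}, $\frac d{dt}\rho^2=-2c\rho^2/(1-ct)$, so $\rho=1-ct$. The target is therefore reached for large $j$. Moreover $R_j^{-2}\int_0^T\|h_j\|^2dt\to c^2T/\alpha$. Let $cT$ decrease to $1-\vartheta$.
\end{proof}

\section{Stabilization}

We treat large, intermediate and small states separately.

\begin{lemma}\label{glue}
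Let $\lambda>0$. Consider a time-independent closed loop whose solutions satisfy $|dN/dt|\le MN$. Assume that there are $R_1,r,T_1,T_2>0$ such that
\begin{itemize}
\item[(a)] $N(1)\le e^{-\lambda}N(0)$ whenever $N(0)\ge R_1$;
\item[(b)] $N(t)\le r$ for some $t\le T_1$ whenever $N(0)\le R_1$;
\item[(c)] $N(T_2)\le e^{-\lambda T_2}N(0)$ whenever $N(0)\le r$.
\end{itemize}
Then \eqref{decay} holds on $L^2_\mu$ with $C=e^{(M+\lambda)(1+T_1+T_2)}$.
\end{lemma}

\begin{proof}
Iterate (a) until $N\le R_1$, use (b) once, and then iterate (c). The function $e^{\lambda t}N(t)$ does not increase across a complete step of type (a) or (c). The rest of $[0,t]$ has length at most $1+T_1+T_2$.
\end{proof}

\begin{lemma}\label{high}
We have $\lambda_*\le\alpha$.
\end{lemma}

\begin{proof}
We work in the complexification of $L^2_0$. For $n\ge1$, $\A e_n=i\omega_ne_n$, with $\omega_n=\mu n-n^2$ for BO and $\omega_n=\mu n+n^3$ for KdV. For large $n$ and $0<|l|\le n/2$ we have $|\omega_{n+l}-\omega_n|\ge n$. Hence
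\[
\phi_n=e_n+\sum_{0<|l|\le n/2}\frac{\widehat{a^2}(l)}{i(\omega_{n+l}-\omega_n)}\,e_{n+l}
\]
satisfies $\|\phi_n-e_n\|\to0$. Since $\|\G^2e_n-a^2e_n\|\to0$, we get $\|(\A-\G^2-i\omega_n+\alpha)\phi_n\|\to0$. It follows that $\|e^{t(\A-\G^2)}\|\ge e^{-\alpha t}$ for all $t\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let first $f=-\beta\G^2u$ with a constant $\beta>0$. By \eqref{energy} and Proposition \ref{equi},
\[
N(t)^2=N(0)^2-2\alpha\beta\int_0^tN^2\,dt'+o(N(0)^2)
\]
uniformly on $[0,T]$. Solving this integral equation gives
\begin{equation}\label{large}
\sup_{t\le T}\big|N(t)^2-e^{-2\alpha\beta t}N(0)^2\big|=o(N(0)^2)\qquad\text{as }N(0)\to\infty.
\end{equation}
With $\beta=1$ this is the limit in (ii).

For BO the error in \eqref{large} is $O(N(0)^{11/6})$. So there is $R_0$ such that, if $N(0)\ge R_0$ and $t\le1$,
\[
\big|\log(N(t)/N(0))+\alpha t\big|\le CN(0)^{-1/6}\le\alpha/2.
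\]
Now let $t$ be arbitrary with $N(t)\ge R_0$. Since $N$ is nonincreasing, this estimate applies from each integer time $l\le t$. It gives $N(l)\ge e^{\alpha(\lfloor t\rfloor-l)/2}N(t)$. The errors are thus bounded by a geometric series, and \eqref{law} follows.

To prove (i), let $0<\lambda<\lambda_*$ and apply Lemma \ref{glue}. Condition (a) follows from \eqref{large}, because $\lambda<\alpha$ by Lemma \ref{high}. For (c), choose $T_2$ with $\|e^{T_2(\A-\G^2)}\|\le\frac12e^{-\lambda T_2}$ and use Lemma \ref{lin}. Condition (b) then follows from Theorem B.

Conversely, assume that \eqref{decay} holds on $L^2_\mu$. Apply it to $u_0=\mu+\iota w$ and let $\iota\to0$. Lemma \ref{lin} gives $\|e^{t(\A-\G^2)}\|\le Ce^{-\lambda t}$, so $\lambda\le\lambda_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rapid}]
We use a large gain for large states and Slemrod's feedback \cite{Sl} for small ones. We pass from the natural feedback to Slemrod's slowly on the scale $\log N$.

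\emph{A path of linear feedbacks.} Let $\ell=\lambda+1$. On $L^2_0$, for $0\le\sigma\le1$, define
\[
Q=\int_0^1e^{-2\ell t}e^{-t\A}\G^2e^{t\A}\,dt,\qquad Q_\sigma=(1-\sigma)I+\sigma Q,\qquad B_\sigma=\G^2Q_\sigma^{-1}.
\]
By Theorem A, the operators $Q_\sigma$ are uniformly positive. An integration by parts gives $\A Q-Q\A\le\G^2-2\ell Q$. If $w_t=(\A-B_\sigma)w$ and $\phi=Q_\sigma^{-1}w$, then
\[
\frac d{dt}\langle Q_\sigma\phi,\phi\rangle=\big\langle(\A Q_\sigma-Q_\sigma\A-2\G^2)\phi,\phi\big\rangle\le-2\ell\sigma\langle Q\phi,\phi\rangle.
\]
Hence $e^{t(\A-B_\sigma)}$ is exponentially stable for $\sigma>0$, with rate $\ell$ for $\sigma=1$. For $\sigma=0$ it is exponentially stable by Theorem A. Exponential stability persists, with uniform constants, under small bounded perturbations. By compactness of $[0,1]$ there is $T\ge1$ such that $\|e^{T(\A-B_\sigma)}\|\le1/4$ for all $\sigma$.

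\emph{Large states.} Let $\beta_1=\max(1,\ell/\alpha)$ and $M=\beta_1\sup_\sigma\|B_\sigma\|$. If $f=-\beta(t)\G^2u$ with $1\le\beta(t)\le\beta_1$, then \eqref{energy} and Proposition \ref{equi} give
\[
N(1)^2\le N(0)^2-2\alpha N(1)^2+o(N(0)^2).
\]
So there is $R_*$, independent of the function $\beta$, such that
\begin{equation}\label{contr}
N(1)^2\le N(0)^2/(1+\alpha)\qquad\text{if }N(0)\ge R_*.
\end{equation}
Choose a smooth $\beta:[0,\infty)\to[1,\beta_1]$ equal to $1$ on $[0,R_*]$ and to $\beta_1$ on $[2R_*,\infty)$.

\emph{Small states.} By Lemma \ref{lin} there are $\eta>0$ and $0<r_1\le e^{-MT}R_*$ with the following property. If $f=-B_{\sigma(t)}(u-\mu)$ and $\sigma(t)$ varies by at most $\eta$ on $[0,T]$, then
\begin{equation}\label{half}
N(T)\le N(0)/2\qquad\text{if }N(0)\le r_1.
\end{equation}
Choose a smooth $\sigma:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and to $0$ on $[r_1,\infty)$, with $|r\,d\sigma/dr|\le\eta/(MT)$. Define
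\[
\mathcal K(r)=\beta(r)\,\G\,Q_{\sigma(r)}^{-1}.
\]

\emph{Conclusion.} This feedback is globally Lipschitz and $|dN/dt|\le MN$. In particular $\sigma(N(t))$ varies by at most $\eta$ in time $T$. We check the hypotheses of Lemma \ref{glue}. If $N(0)$ is large, then $f=-\beta_1\G^2u$ on $[0,1]$, and (a) follows from \eqref{large}. If $N(0)$ is small, then $f=-B_1(u-\mu)$ on any fixed time interval, and (c) follows from Lemma \ref{lin} since $\ell>\lambda$. For (b), a solution with $N(0)\le R_1$ reaches $\{N\le R_*\}$ in bounded time by \eqref{contr}. It then solves \eqref{damped} as long as $N\ge r_1$, which lasts a bounded time by Theorem B. Finally, a bounded number of applications of \eqref{half} brings it into $\{N\le r\}$.
\end{proof}

\appendix

\section{Two computations}

\begin{proof}[Proof of \eqref{comm}]
We have $XD=(D+k)X$ and $X^*X=I-P_k$. Every Toeplitz operator satisfies $T_b=XT_bX^*$, so $[X,T_b]=XT_bP_k$. This gives the first identity. Next,
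\[
B+iL^2=i(D^2-DT_q-T_qD+T_{|D|q}),
\]
and
\begin{gather*}
[X,D^2]=(2kD+k^2)X,\qquad[X,DT_q]=kT_qX+XDT_qP_k,\\
[X,T_qD]=kT_qX+XT_qDP_k.
\end{gather*}
Since $DT_q=T_{Dq}+T_qD$, we obtain
\[
[X,B+iL^2]=i(2kL+k^2)X-2iXT_qDP_k+iXT_{|D|q-Dq}P_k.
\]
The symbol $|D|q-Dq$ has only negative frequencies. Its Toeplitz operator therefore preserves the range of $P_k$, on which $X$ vanishes. So the last term is zero.
\end{proof}

\begin{proof}[Proof of \eqref{bal}]
Recall that a prime denotes $\e\partial_x$. Let $m'+m^2=v-z$ and $\mathcal J=(2v+4z)m-v'$. Then
\[
\mathcal J''+2m\mathcal J'=4v'(m'+m^2)+(2v+4z)(m'+m^2)'-v'''=6vv'-v'''.
\]
Since $m_t'+2mm_t=v_t$, equation \eqref{kdv} shows that $r=m_t-\partial_x\mathcal J$ satisfies $r'+2mr=F$.

Now let $(m_1,z_1,r_1)$ and $(m_2,z_2,r_2)$ be two such triples, with $\xi=m_1-m_2\ne0$. Put $\varsigma=m_1+m_2$ and
\[
\mathcal V=4(z_1+z_2)-2v+4m_1m_2=4(z_1+z_2)-2v+\varsigma^2-\xi^2.
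\]
We have
\begin{gather*}
\xi'=-\varsigma\xi-(z_1-z_2),\qquad2\varsigma'=4v-2(z_1+z_2)-\varsigma^2-\xi^2,\\
\e(\xi_t-r_1+r_2)=\big(2(v+z_1+z_2)\xi+2(z_1-z_2)\varsigma\big)'.
\end{gather*}
Consequently,
\begin{align*}
\e(\xi_t-r_1+r_2)+\mathcal V'\xi-\mathcal V\xi'
&=2\varsigma'(\varsigma\xi+z_1-z_2)+\xi'\big(4v-2(z_1+z_2)-\varsigma^2-\xi^2\big)\\
&=-2\varsigma'\xi'+2\xi'\varsigma'=0.
\end{align*}
This means that
\[
\partial_t\frac1\xi=\partial_x\frac{\mathcal V}\xi-\frac{r_1-r_2}{\xi^2}.
\]
The choice $(m_1,z_1)=(m_+,z)$, $(m_2,z_2)=(\bar m_+,\bar z)$ gives the equation for $g$. The choice $(m_1,m_2)=(m_-,m_+)$, $z_1=z_2=z$ gives an equation for $G$, and twice its imaginary part is the equation for $n$.
\end{proof}

\end{document}
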